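\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,dsfont}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\one}{\mathds 1}
\newcommand{\la}{\lambda}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\sat}{\mathsf{sat}}
\newcommand{\tr}{\mathtt t}
\newcommand{\fa}{\mathtt f}
\newcommand{\mm}{\mathtt m}
\newcommand{\ent}{\mathtt s}
\newcommand{\ff}{\mathsf f}
\newcommand{\RR}{\mathsf R}
\newcommand{\SSS}{\mathscr S}

\title{One-step replica symmetry breaking of random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Statistical physics predicts that a random $k$-\textsc{sat} formula passes through a \emph{condensation} phase shortly before it becomes unsatisfiable. In this phase a bounded number of clusters carry almost all solutions, their weights follow a Poisson--Dirichlet law, and the overlap of two random solutions takes two values. We prove this for all large $k$ and all but a vanishing fraction of the values of the number of clauses. The result concerns the uniform measure on solutions, with no perturbation. The Poisson--Dirichlet parameter is deterministic and has the predicted value up to $o_k(1)$. In particular, condensation begins at density $2^k\log 2-\frac32\log 2+o_k(1)$. The proof uses no second moment estimate for clusters. It rests on the fact that attaching a bounded tree to a random formula does not asymptotically change its law.
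\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A random constraint satisfaction problem (r\textsc{csp}) asks for values of $n$ variables that meet $m\approx\alpha n$ randomly drawn constraints. The cavity method predicts how the set of solutions changes as $\alpha$ grows \cite{kmrsz,mrs}. The last phase before unsatisfiability is the \emph{condensation regime}. Nam, Sly and Sohn \cite{nss1,nss2} gave the first description of this regime at the level of clusters, for random regular \textsc{nae-sat}. Their moment computations rely on the regularity and the symmetry of that model, and they leave open the law of the cluster weights. We treat random $k$-\textsc{sat}, which has neither feature, and we identify this law.

Let $\Phi=\Phi(n,m)$ consist of $m=\lfloor\alpha n\rfloor$ independent clauses. Each is the \textsc{or} of $k$ distinct uniformly chosen variables with independent uniform signs. Let $Z=Z_m$ be the number of solutions. We use two known facts, for $k$ large.

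\begin{itemize}
\item (\cite{dss,cp}) There is a threshold $\alpha_\sat=2^k\log2-\frac12(1+\log 2)+o_k(1)$ such that $\Phi$ is satisfiable with high probability (w.h.p.) for $\alpha<\alpha_\sat$, and unsatisfiable w.h.p.\ for $\alpha>\alpha_\sat$.
\item (\cite{am,oaivar}) For all but countably many $\alpha<\alpha_\sat$ there is a constant $\ff(\alpha)$ with
\begin{equation}\label{eq:f}
n^{-1}\log Z\longrightarrow \ff(\alpha)\quad\text{in probability.}
\end{equation}
Abbe and Montanari \cite{am} prove this below any density at which $\P(Z=0)=O((\log n)^{-2})$. (Their number of clauses is random; monotonicity transfers the result to fixed $m$ at continuity points of $\ff$.) By \cite{oaivar}, the length of the first unsatisfiable prefix of the clause sequence has variance $O(n)$. Hence $\P(Z=0)=O(1/n)$ for every $\alpha<\alpha_\sat$.
\end{itemize}

We work in the interval $I=(2^k\log2-2,\alpha_\sat)$. There, w.h.p., any two solutions are either within Hamming distance $2^{-k/2}n$ or at distance close to $n/2$ (Lemma \ref{lem:gap}). Being at distance less than $n/4$ is therefore an equivalence relation, and we call its classes \emph{clusters}. Let $w_1\ge w_2\ge\cdots$ be the fractions of the solutions that they contain.

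For $0<\la<1$, the Poisson--Dirichlet law $\PD(\la)$ is the law of the points of a Poisson process of intensity $u^{-1-\la}du$ on $(0,\infty)$, ranked and divided by their sum. We let $\PD(1)$ be the point mass at the zero sequence, and give sequences the product topology. We say that a convergence in law holds \emph{in measure on $I$} if, for every $\eta>0$, the set of $\alpha\in I$ at which the L\'evy--Prokhorov distance to the limit exceeds $\eta$ has Lebesgue measure tending to $0$ as $n\to\infty$. Thus only $o(n)$ values of $m$ are excluded. Finally, define the increasing function
\[
\mathsf c(\la)=1+\tfrac12\log 2-2^{\la-1}(1-\la\log 2),\qquad \mathsf c(0)=\tfrac12(1+\log2),\quad \mathsf c(1)=\tfrac32\log 2 .
\]

\begin{thm}\label{thm1}
Let $k\ge k_0$, where $k_0$ is an absolute constant. There is a measurable function $\la:I\to(0,1]$ with the following properties.
\begin{enumerate}
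\item[\textnormal{(a)}] The cluster weights $(w_j)_{j\ge1}$ of $\Phi$ converge in law to $\PD(\la(\alpha))$, in measure on $I$.
\item[\textnormal{(b)}] Write $\alpha=2^k\log 2-c$. For almost every $\alpha\in I$, if $\la(\alpha)<1$ then $c=\mathsf c(\la(\alpha))+o_k(1)$, and if $\la(\alpha)=1$ then $c\ge\mathsf c(1)-o_k(1)$.
\end{enumerate}
\end{thm}

When $\la<1$, a $\PD(\la)$ sequence is strictly positive and sums to one. So from density $2^k\log2-\frac32\log2+o_k(1)$ up to $\alpha_\sat$, a bounded number of clusters contain all but an arbitrarily small fraction of the solutions, with probability arbitrarily close to one. In the part of $I$ below $2^k\log2-\frac32\log2-o_k(1)$, every cluster has vanishing weight.

\begin{remark}
The exceptional values of $m$ have a single source. We need that one more clause is unlikely to reduce $Z$ by an unbounded factor; this is condition \eqref{eq:ND} below. Our proof applies along every sequence of $n$ satisfying \eqref{eq:f} and \eqref{eq:ND}. We prove \eqref{eq:ND} only for most $m$, although we expect it to hold for all.
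\end{remark}

\begin{remark}
When $\la(\alpha)<1$, it is characterized exactly: the clusters described by the cavity fixed point with parameter $\la(\alpha)$ have entropy $\ff(\alpha)$ (Section \ref{sec:proofs}). The cavity method also predicts a closed formula for $\ff(\alpha)$. We do not use this formula, and we verify its consequence for $\la(\alpha)$ only to the accuracy stated in (b).
\end{remark}

\subsection{One-step replica symmetry breaking}

Theorem \ref{thm1} alone would allow further structure inside the clusters, or a hierarchy among them. One-step replica symmetry breaking (1\textsc{rsb}) is the assertion that there is none. For $\sigma,\sigma'\in\{\pm1\}^n$, let $R(\sigma,\sigma')=n^{-1}\sum_v\sigma_v\sigma'_v$ be their overlap.

\begin{thm}\label{thm2}
Let $k\ge k_0$. There are functions $q_0(\alpha)\le 2k2^{-k/2}$ and $q_1(\alpha)\ge 1-2^{1-k/2}$, given by \eqref{eq:q}, such that the following holds in measure on $I$. If $\sigma,\sigma'$ are independent uniform solutions of $\Phi$, then
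\[
R(\sigma,\sigma')-q_1(\alpha)\one\{\text{same cluster}\}-q_0(\alpha)\one\{\text{different clusters}\}\longrightarrow0
\]
in probability. In particular, the law of the overlap converges to $\la(\alpha)\delta_{q_0(\alpha)}+(1-\la(\alpha))\delta_{q_1(\alpha)}$.
\end{thm}

The proof also describes the inside of a typical cluster. Once its frozen variables are fixed, all but an arbitrarily small fraction of the remaining variables lie in independent trees of bounded size (Lemma \ref{lem:finite}).

\subsection{Related works}

The predictions proved here are from \cite{kmrsz,mrs}. Condensation was first established at the level of the free energy, for example for graph coloring \cite{bchrv}, regular $k$-\textsc{sat} \cite{bc} and regular \textsc{nae-sat} \cite{ssz}. For regular \textsc{nae-sat}, the bounded number of dominant clusters and the two-valued overlap are due to \cite{nss1,nss2}, which are the closest earlier works. Sly and Sohn \cite{ss} found the local limit of a solution in that model, and list the Poisson--Dirichlet law as open for every sparse r\textsc{csp} in the 1\textsc{rsb} class.

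For random $k$-\textsc{sat}, separated clusters and frozen variables were found in \cite{mmz,ar}, and the reconstruction threshold was recently located in \cite{wyyz}. Replica symmetry is known to fail at positive temperature near $\alpha_\sat$ \cite{cmr}. The M\'ezard--Parisi formula \cite{oaimp,panmp,pansat} expresses free energies of diluted models, and the satisfiability threshold, as infima over hierarchies of arbitrary depth. Our results concern instead the unperturbed measure on solutions, and they show that its hierarchy has one level.

Several of our tools come from spin glass theory. The derivation of Poisson--Dirichlet weights from the Ghirlanda--Guerra identities \cite{gg} is classical; see \cite{panbook,tal}. Versions of these identities for diluted models appear in \cite{df,pangg}. The idea that invariance under random reweighting forces such a structure is from \cite{ac,ra,aa}, and a related invariance argument was applied to the spherical $p$-spin model in \cite{sz}. Our use of exchangeable arrays and cavity equations follows Panchenko \cite{pan1rsb}. The contraction in Section \ref{sec:contr} is in the spirit of Talagrand's high temperature arguments \cite{tal} and of the analysis of survey propagation in \cite{dss}.

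\subsection{Heuristic description of condensation}

For large $k$, the entropy of a cluster comes mostly from isolated free variables. A cluster with $x2^{-k}n$ of them has size $e^{ns}$ with $s\approx x2^{-k}\log2$. The predicted number of such clusters is $e^{n\Sigma}$, where
\[
2^k\Sigma\approx c-\tfrac12\log 2-1+x-x\log(2x).
\]
In the condensation regime the largest clusters are those with $\Sigma=0$. If their sizes are independent, they form a Poisson process with exponent $\la=-d\Sigma/ds=\log_2(2x)$. Substituting $x=2^{\la-1}$ in $\Sigma=0$ gives $c=\mathsf c(\la)$.

\subsection{Proof ideas}

The degrees in $\Phi$ fluctuate, which is the main obstacle to moment methods. We use these fluctuations instead. Every finite tree formula occurs in $\Phi$ a concentrated, linear number of times, so attaching one more copy does not asymptotically change the law of $\Phi$. The limiting solution measure is thus invariant under a large family of random reweightings. From this we derive Ghirlanda--Guerra identities with a possibly random parameter $\la$. They show that the weights are $\PD(\la)$ and that the clusters form an exchangeable sequence independent of the weights.

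Next we attach a new variable with its clauses. Exchangeability turns this into an exact recursion for the \emph{survey} of a variable, which is the law of its local environment across clusters. The recursion contracts in mean square because the signs of the clauses cancel. This rules out structure inside the clusters and among them. Finally, the entropy of a cluster is strictly increasing in $\la$, and it must equal $\ff(\alpha)$ when the weights do not vanish. This determines $\la$.

\subsection{Organization of the article}

Section \ref{sec:model} constructs the limiting measure and Section \ref{sec:weights} identifies its weights. Section \ref{sec:cavity} derives the cavity equation and Section \ref{sec:contr} proves the contraction. The theorems are proved in Section \ref{sec:proofs}. Appendix \ref{sec:app} contains a first moment estimate.

\subsection{Notational conventions}

We set $\delta=2^{-k/2}$ and $\gamma=2^{-k/5}$. The letter $C$ denotes absolute constants, and $o_k(1)$ is uniform in $\alpha\in I$ and $\la$. We write $S(\phi)=\int\phi\,dS$. The total variation norm of a signed measure is $\|\cdot\|$, and the $L^2$ norm of a random variable is $\|\cdot\|_2$.

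\section{The combinatorial model}\label{sec:model}

\subsection{Clusters and marks}

A variable is \emph{frozen} in a cluster if it is constant there. The following estimate uses the arguments of \cite{mmz,ar} and is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:gap}
Let $\alpha\in I$. W.h.p., any two solutions are at distance less than $\delta n$ or within $k\delta n$ of $n/2$, and every cluster has fewer than $\delta n$ variables that are not frozen.
\end{lemma}

Fix a cluster $\mathcal C$. Delete the clauses containing a frozen true literal, and delete the frozen false literals from the other clauses. By Lemma \ref{lem:gap}, the solutions of this \emph{residual formula} correspond exactly to the elements of $\mathcal C$. Each of its clauses has at least two literals.

To a literal $\ell$ we attach a symbol $\tau$. It is $\tr$ or $\fa$ if $\ell$ is frozen true or frozen false. Otherwise it is the isomorphism class of the residual component of $\ell$, rooted at $\ell$, if this component is a tree, and it is $\infty$ if not. Let $|\tau|$ be the number of variables, with $|\tr|=|\fa|=0$ and $|\infty|=\infty$. We topologize the symbols as the one-point compactification of the finite ones. For finite $\tau$, let $\mm(\tau)$ be the probability that the root literal is false in a uniform solution of $\tau$, with $\mm(\tr)=0$ and $\mm(\fa)=1$. A tree formula without unit clauses has no frozen variable, so
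\begin{equation}\label{eq:soft}
2^{-|\tau|}\le\mm(\tau)\le1-2^{-|\tau|}\qquad\text{if }0<|\tau|<\infty .
\end{equation}

Until large components have been ruled out, we need a substitute for $1-\mm(\tau)$. Let $B_r(\ell)$ be the set of variables within distance $r$ of $\ell$, where variables sharing a clause are adjacent. With $\mu$ the uniform measure on solutions, put
\[
\pi^r=\min_{\sigma\in\mathcal C}\ \mu\big(\ell\text{ is true}\,\big|\,\text{the values of }\sigma\text{ outside }B_r(\ell)\big).
\]
Resampling a ball of size $o(n)$ does not leave $\mathcal C$. Hence $\pi^r$ is nondecreasing in $r$, equals $1$ if $\tau=\tr$, and equals $0$ if $\tau=\fa$. The \emph{mark} of $\ell$ in $\mathcal C$ is $M=(\tau,(\pi^r)_{r\ge0})$. It takes values in a compact metric space.

Draw independent uniform literals $\ell_1,\ell_2,\dots$, which we call \emph{sites}. The \emph{state} of $\mathcal C$ is $\chi=(\nu,(M_i)_{i\ge1})$. Here $M_i$ is the mark of $\ell_i$, and $\nu$ is the joint law of the values $\sigma_i\in\{\pm1\}$ of the sites in a uniform element of $\mathcal C$. Let $\G_n$ be the random probability measure that gives the state of each cluster its weight.

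\subsection{Gadgets}

A \emph{gadget} $g$ is a formula whose factor graph is a forest, with its variables divided into \emph{ports} and \emph{inner variables}. We form $\Phi\oplus g$ by adding the inner variables and the clauses of $g$ to $\Phi$, with the first few sites substituted for the ports. The \emph{weight} $\psi$ of $g$ is the number of ways to extend given port values to a solution of $g$.

\begin{lemma}\label{lem:gadget}
Let $g$ have $j$ inner variables and $j'$ clauses. After a random relabeling, $\Phi(n,m)\oplus g$ is within total variation distance $o(1)$ of $\Phi(n+j,m+j')$. For connected $g$ this holds jointly with the position of $g$, if in $\Phi(n+j,m+j')$ we choose a uniform copy of $g$ whose inner variables occur in no other clause.
\end{lemma}

\begin{proof}
By induction we may assume that $g$ is connected. The ports receive distinct variables w.h.p., and on this event the pair (formula, copy of $g$) is uniform among all such pairs. The formula thus has the law of $\Phi(n+j,m+j')$ biased by the number of copies. Since $g$ is a tree, this number has mean of order $n$. Its variance is $O(n)$ by the Efron--Stein inequality, so the density tends to $1$ in $L^1$.
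\end{proof}

Isolated variables and isolated clauses are gadgets too. Add $kj'$ isolated variables to $\Phi\oplus g$, and add $j$ isolated variables and $j'$ isolated clauses to $\Phi$. The two resulting laws are within $o(1)$ of each other. These isolated pieces change neither the cluster weights nor, w.h.p., the marks at finitely many sites. So \emph{$\Phi\oplus g$ and $\Phi$ give the same limits of $\G_n$.}

We need three constructions. Weights are considered up to a constant factor.

\begin{enumerate}
\item[(G1)] A clause consisting of a port and $k-1$ inner variables multiplies the weight of one value of the port by $1-2^{1-k}$. Attach many such clauses to one of these inner variables, favoring the value that satisfies the first clause. The factor then becomes arbitrarily close to $1$. Products of such factors give a dense set of unary weights in $(0,\infty)$, which may be placed on any variable.

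\item[(G2)] Join an inner variable $y$ to each of $r$ ports by a clause containing $y$, the port, and $k-2$ new inner variables. Give weight $b$ to the event that $y$ is false. For a dense set of $b>0$ we obtain the weight
\[
1+b\varphi_r,\qquad \varphi_r=\prod_{j=1}^r\big(1-2^{2-k}\one\{\text{port $j$ is false}\}\big),
\]
in which the term $b\varphi_r$ corresponds to $y$ being false.

\item[(G3)] Every nonzero gadget weight is a limit of strictly positive ones. To see this, replace each port $\ell$ by an inner variable $y$ and add a clause containing $\neg y$ and $\ell$. Bias the other $k-2$ literals of this clause towards false, so that $y\wedge\neg\ell$ gets a small relative weight $\epsilon>0$. Give weights $t$ and $1/t$ to $y$ and $\ell$ being true. The pairs $(\ell,y)$ that agree now have weight $1$, and the other two have weights $1/t$ and $\epsilon t$. Let $t\to\infty$ and $\epsilon t\to0$.
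\end{enumerate}

\subsection{The limiting measure}

Until the end of Section \ref{sec:contr}, we fix $\alpha\in I$ satisfying \eqref{eq:f}, and a sequence of $n$ along which
\begin{equation}\label{eq:ND}
\lim_{t\to\infty}\limsup_{n}\ \P\big(Z_{m+1}\le e^{-t}Z_m\big)=0 .
\end{equation}
Here $Z_{m+1}$ refers to $\Phi$ with one more random clause. By compactness we may assume that $\G_n$ converges in law to a random measure $\G$. Its law is invariant under permutations of the sites. We write $\pi=\lim_r\pi^r$.

A \emph{replica} is a sequence $(\sigma_i,M_i)_{i\ge1}$ obtained by drawing $\chi$ from $\G$ and then $\sigma$ from $\nu$. We write $\langle\cdot\rangle$ for the average over independent replicas. By exchangeability, two replicas $l,l'$ have an overlap $R_{ll'}=\lim_N N^{-1}\sum_{i\le N}\sigma_i^l\sigma_i^{l'}$.

Lemma \ref{lem:gap} passes to the limit as follows. Almost every state has frozen sites of density at least $1-\delta$. Two replicas either come from the same state and have overlap at least $1-2\delta$, or come from different states and have overlap at most $2k\delta$ in absolute value. The partition of a sample into clusters therefore converges in law, and so $(w_j)$ converges to the ranked masses of the atoms of $\G$.

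For a gadget of weight $\psi$, put $z(\chi)=\nu(\psi)$. Define $\G^\psi$ by reweighting $\G$ by $z$, reweighting each $\nu$ by $\psi$, and deleting the ports from the list of sites.

\begin{lemma}\label{lem:inv}
If $\psi$ is strictly positive, then $\G^\psi$ has the law of $\G$. For every gadget of nonzero weight, $\G(z)>0$ almost surely.
\end{lemma}

\begin{proof}
If $\psi>0$, every solution of $\Phi$ extends. The clusters of $\Phi\oplus g$ thus project onto those of $\Phi$. The other sites are far from the ports w.h.p., so their marks are unchanged in the limit. The map $\G\mapsto\G^\psi$ is continuous, and the first claim follows from Lemma \ref{lem:gadget}.

For the second claim it suffices, by symmetry of the signs, to show that $N$ given sites are all true with positive $\langle\cdot\rangle$-probability. Let $E_j$ be the event that $j$ unit clauses and $N-j$ clauses of length $k$, on disjoint sites, are jointly satisfied with $\langle\cdot\rangle$-probability zero. By Lemma \ref{lem:gadget}, condition \eqref{eq:ND} applies to each of $N$ successive new clauses. Hence $\P(E_0)=0$.

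Suppose that $\P(E_j)=0$, and condition $\langle\cdot\rangle$ on $j$ unit clauses and $N-j-1$ long ones. The events that a further site is almost surely false are exchangeable, and $k$ of them occur together with probability zero. By de Finetti's theorem each has probability zero. Thus $\P(E_{j+1})=0$.
\end{proof}

\section{The cluster weights}\label{sec:weights}

\begin{prop}\label{prop:GG}
There is a random variable $\Lambda$, defined jointly with $\G$, such that the following holds under the conditional law given $\Lambda$. For every continuous $\phi$ and every bounded measurable function $F$ of $N$ replicas,
\begin{equation}\label{eq:GG}
N\,\E\langle F\phi(R_{1,N+1})\rangle=\E\langle\phi(R_{12})\rangle\,\E\langle F\rangle+\sum_{l=2}^N\E\langle F\phi(R_{1l})\rangle .
\end{equation}
\end{prop}

\begin{proof}
Let $\varphi_r^l$ be the value of $\varphi_r$ in replica $l$. Averaging over the choice of ports replaces $\varphi_r^l$ by the constant $\bar\varphi_r=(1-2^{1-k})^r$. It replaces $\varphi^l_r\varphi_r^{l'}$ by $\phi_r(R_{ll'})$, where
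\[
\phi_r(R)=\big(1-2^{2-k}+4^{1-k}(1+R)\big)^r .
\]
These polynomials span all polynomials, so it suffices to prove \eqref{eq:GG} for them.

Fix $J$ and a small $b>0$. For each $r\le J$, attach $T$ copies of the gadget (G2) with a parameter $b_r\in[b,eb]$. Let $\langle\cdot\rangle_*$ be the resulting average. On the remaining sites it has the law of $\langle\cdot\rangle$, by Lemma \ref{lem:inv}. Let $O_r$ be the number of copies of type $r$ in which $y$ is false. The derivative of $\langle O_r\rangle_*$ in $\log b_r$ is the variance of $O_r$ under $\langle\cdot\rangle_*$, and $0\le O_r\le T$. By averaging over the parameters, we can choose them so that each of these variances has expectation at most $2JT$.

Define $\Lambda=(\Lambda_r)_{r\le J}$ by $\langle O_r\rangle_*/T=b_r\bar\varphi_r-b_r^2\Lambda_r$. Let $h$ be bounded and Lipschitz, and let $|F|\le1$ depend on the remaining sites. Let $Y$ be the indicator that $y$ is false in the first replica, for one fixed copy of type $r$. By symmetry among the copies and the variance bound, as $T\to\infty$,
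\begin{equation}\label{eq:thermal}
\E\, h(\Lambda)\langle FY\rangle_*=\E\, h(\Lambda)\,(b_r\bar\varphi_r-b_r^2\Lambda_r)\langle F\rangle_*+o(1).
\end{equation}

Let $\langle\cdot\rangle_\circ$ be the average without this copy. The two averages have bounded densities with respect to each other. By the variance bound again, $\Lambda$ changes by $o(1)$ in $L^1$ if it is computed without this copy. Moreover,
\[
\langle FY\rangle_*=\frac{\big\langle F\,b_r\varphi_r^1\prod_{l=2}^N(1+b_r\varphi_r^l)\big\rangle_\circ}{\langle1+b_r\varphi_r\rangle_\circ^N},
\qquad
\langle F\rangle_*=\frac{\big\langle F\prod_{l=1}^N(1+b_r\varphi_r^l)\big\rangle_\circ}{\langle1+b_r\varphi_r\rangle_\circ^N}.
\]
Expand in $b_r$ and average over the ports of the copy. The second expression becomes $\langle F\rangle_\circ+O(b^2)$. The first becomes $b_r\bar\varphi_r\langle F\rangle_\circ-b_r^2\langle FD_r\rangle_\circ+O(b^3)$, where
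\[
D_r=N\phi_r(R_{1,N+1})-\sum_{l=2}^N\phi_r(R_{1l}).
\]
Substituting in \eqref{eq:thermal} gives
\[
\big|\E\, h(\Lambda)\langle F(D_r-\Lambda_r)\rangle_*\big|\le O_N(b)\|h\|_\infty+o(1).
\]

Let $T\to\infty$ along a subsequence on which the joint law of the measure and $\Lambda$ converges. The overlaps are $L^2$ limits of continuous functions, uniformly, because the marginal law of the measure is fixed. So the inequality passes to the limit, and it then extends to bounded measurable $h$ and $F$. The case $N=1$, $F=1$ shows that $\Lambda_r$ is within $O(b)$ in $L^1$ of $\E[\langle\phi_r(R_{12})\rangle\mid\Lambda]\in[0,1]$. We may therefore take further subsequential limits $b\to0$ and $J\to\infty$. This gives \eqref{eq:GG} for every $\phi_r$.
\end{proof}

\begin{prop}\label{prop:PD}
There are a random $\la\in(0,1]$ and a random probability measure $\Gamma$ on states, both determined by $\G$, with the following properties. If $\la=1$, then $\G=\Gamma$ has no atoms. If $\la<1$, then $\G=\sum_jw_j\delta_{\chi_j}$, where, given $(\la,\Gamma)$, the weights are $\PD(\la)$ and the $\chi_j$ are i.i.d.\ from $\Gamma$ and independent of the weights.
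\end{prop}

\begin{proof}
Condition on $\Lambda$. The indicator that two replicas come from the same state is a continuous function $\phi$ of their overlap, since the overlap has a gap. Define $\la$ by $1-\la=\E\langle\phi(R_{12})\rangle$. If $\la=1$, there are no atoms.

Suppose that $\la<1$. By \eqref{eq:GG}, given the partition of $N$ replicas, the next replica joins a block of size $N_j$ with probability $(N_j-\la)/N$. This is the sampling rule of $\PD(\la)$ \cite[Chapter 3]{pit}, or of a single atom if $\la=0$. A single atom has frozen false sites, which contradicts Lemma \ref{lem:inv}. Hence $\la>0$.

For a function $f$ of $r$ states and $\underline N=(N_1,\dots,N_r)$, put
\[
K_{\underline N}(f)=\E\sum_{j_1,\dots,j_r\text{ distinct}}w_{j_1}^{N_1}\cdots w_{j_r}^{N_r}\,f(\chi_{j_1},\dots,\chi_{j_r}).
\]
Let $f$ be a continuous function that is a polynomial of degree at most $d$ in each $\nu$. If all $N_i\ge\max(d,1)$, then $K_{\underline N}(f)=\E\langle F\rangle$ for a function $F$ of $\sum_iN_i$ replicas. By \eqref{eq:GG}, raising $N_i$ by one multiplies $K_{\underline N}(f)$ by a factor that does not depend on $f$. So $K_{\underline N}(f)/K_{\underline N}(1)$ does not depend on $\underline N$. This ratio defines a symmetric probability measure $\Gamma_r$ on $r$-tuples of states.

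Measures on $[0,1]^r$ are determined by their moments. Hence the mean measure of the points $(w_{j_i},\chi_{j_i})_{i\le r}$, summed over distinct indices, is the product of its weight marginal and $\Gamma_r$. It follows that the first $r$ atoms in size-biased order have states with law $\Gamma_r$, independently of their weights. As $r$ is arbitrary, the states form an exchangeable sequence independent of the weights. Let $\Gamma$ be its de Finetti measure. Finally, $\la$ is recovered from the decay rate of $w_j$, and $\Gamma$ is the limiting empirical measure of the ranked atoms.
\end{proof}

In both cases, replicas from two independent samples of $\Gamma$ have overlap at most $2k\delta$ in absolute value.

\section{The cavity equation}\label{sec:cavity}

\subsection{Surveys}

We use the following theorem \cite[Theorem 2]{ap}. Suppose that the law of an array indexed by $(a,l,i)\in\mathbb N^3$ is invariant under permuting the $a$'s, permuting the $l$'s separately for each $a$, and permuting the $i$'s. Then its entries can be represented as one measurable function of i.i.d.\ uniform variables indexed by $\emptyset$, $a$, $(a,l)$, $i$, $(a,i)$ and $(a,l,i)$.

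Apply this to independent samples $\chi^a$ from $\Gamma$, with independent samples $\sigma^{a,l}$ from $\nu^a$. We obtain i.i.d.\ uniform variables $\omega,v_1,v_2,\dots$ that determine $\Gamma$, with $\la$ a function of $\omega$. A sample from $\Gamma$ is generated from further i.i.d.\ uniform variables $u,\zeta_1,\zeta_2,\dots$ by
\[
M_i=\mathsf M(\omega,u,v_i,\zeta_i),\qquad \nu=\int_0^1\bigotimes_i\mathsf P(\omega,u,t,v_i,\zeta_i)\,dt ,
\]
for measurable functions $\mathsf M$ and $\mathsf P$. We call $u$ the \emph{type}. The \emph{survey} $S_i(u)$ is the law of $M_i$ over $\zeta_i$. Given $\omega$ and any finite set of types, the tuples of surveys at different sites are i.i.d.

For bounded measurable $\phi$ and $h$, the averages $N^{-1}\sum_{j\le N}\phi(M_j)h(v_j)$ converge. Their limits determine the map from $v$ to the survey, for almost every $v$. Thus $S_i(u)$ is a function of the marks outside any finite set. It is also the conditional law of $M_i$ under $\Gamma$, given the marks outside any finite set containing $i$. In particular, the surveys depend only on $\Gamma$ and the sampled state, and not on the representation.

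For a survey $S$, put
\[
F=S(\tau=\fa),\qquad G=S(\tau\ne\tr),\qquad p=S(\pi),\qquad\text{so that}\quad F\le1-p\le G .
\]

\begin{lemma}\label{lem:apriori}
For almost every $(\omega,u)$, we have $\|F-\frac12\|_2\le\gamma$ and $\|G-\frac12\|_2\le\gamma$, where the norms are taken over $v$.
\end{lemma}

\begin{proof}
The bound on the density of non-frozen sites gives $\|G-F\|_2^2\le\delta$. Let $B(u)=1-G-F$, viewed as an element of $L^2(dv)$. For independent $u,u'$, the inner product of $B(u)$ and $B(u')$ is within $2\delta$ of the overlap, so it is at most $2k\delta+2\delta$. Taking both vectors close to a point in the support of their law gives $\|B(u)\|_2^2\le3k\delta$. The two bounds imply the claim.
\end{proof}

\subsection{Adding a variable}

The \emph{star} is the random gadget with one inner variable $x$ and with $k-1$ ports in each clause. It has independent Poisson$(k\alpha/2)$ numbers of \emph{positive} clauses, which contain $x$, and \emph{negative} clauses, which contain $\neg x$. Its weight is $\psi=\psi^++\psi^-$, where $\psi^\pm$ indicates that every clause of that sign has a true port.

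In a given state, a clause is \emph{active} if none of its ports has $\tau=\tr$. It is a \emph{warning} if all its ports have $\tau=\fa$. Writing $\prod_\pm$ for the product over the clauses $b$ of one sign, put
\[
L^\pm=\prod\nolimits_\pm\Big(1-\prod_{j\in b}(1-\pi_j)\Big).
\]
At finite $n$, the balls around the ports are conditionally independent given their exterior. Hence $L^\pm\le\nu(\psi^\pm)$, and so
\begin{equation}\label{eq:z}
\max(L^+,L^-)\le z^\la\le\one\{\text{no positive warning}\}+\one\{\text{no negative warning}\}.
\end{equation}

\begin{prop}\label{prop:cavity}
One can construct, jointly with $\Gamma$ and an independent star, a measure $\Gamma'$ on states indexed by a new site $0$ and the sites that are not ports, such that $(\la,\Gamma')$ has the law of $(\la,\Gamma)$. Almost surely there is a coupling of $\chi\sim z^\la\Gamma/\Gamma(z^\la)$ and $\chi'\sim\Gamma'$ with the following properties.
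\begin{enumerate}
\item[\textnormal{(a)}] The marks at the sites that are not ports agree.
\item[\textnormal{(b)}] If there is a positive warning then $\tau'_0=\tr$, and if there is a negative one then $\tau'_0=\fa$. If there is no warning and all ports of active clauses have finite $\tau$, then $\tau'_0$ is the tree obtained by joining their trees to $x$ through the active clauses.
\item[\textnormal{(c)}] $\pi'_0\ge L^-/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Attach the star to $\Phi$ and let site $0$ be the literal $x$. A uniform literal of $\Phi$ and its negation occur in asymptotically independent Poisson$(k\alpha/2)$ numbers of clauses. The number of literals with given values of these two counts is concentrated. By Lemma \ref{lem:gadget}, the measure built from the new formula therefore converges to a copy $\G'$ of $\G$.

Each new cluster extends one old cluster. Record both states and pass to a further subsequence. This gives a random measure on pairs $(\chi,\chi')$. Its second marginal is $\G'$. Its first marginal is $z\G/\G(z)$, since $\G(z)>0$ by Lemma \ref{lem:inv}.

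W.h.p.\ any finitely many sites are far apart in $\Phi$. Then (b) holds in every cluster, because a tree formula without unit clauses has no frozen variable. Given the values outside $B_{r+1}(x)$, the weight of $x$ being false is at most $1$, and the weight of $x$ being true is at least $L^-$ computed with $\pi^r$. This gives (c). The new cluster projects into the old one. So at a site $i$ that is not a port, $\tau_i'=\tau_i$ unless $\tau_i=\infty$, and $\pi_i^r$ can only increase. These relations define closed sets, so they hold in the limit.

To obtain (a), let $\phi$ be $\one\{\tau_i\ne\infty\}$ or $\pi_i^r$. We know that $\phi(\chi')\ge\phi(\chi)$, and the mean of $\phi(\chi')$ is $\E\,\G(\phi)$. Approximate $\psi$ by positive weights as in (G3). By Lemma \ref{lem:inv} and dominated convergence, the mean of $\phi(\chi)$, which is $\E[\G(z\phi)/\G(z)]$, also equals $\E\,\G(\phi)$. Hence $\phi(\chi')=\phi(\chi)$ almost surely.

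If $\la=1$, the proof is complete. If $\la<1$, the atoms of the two marginals correspond to each other. Multiply the points of the Poisson process defining $\PD(\la)$ by the factors $z(\chi_j)$. By the mapping theorem, the result is a constant multiple of a copy of the same process, now with i.i.d.\ states of law $z^\la\Gamma/\Gamma(z^\la)$. Thus $\G'$ has the same parameter $\la$. Let $\Gamma'$ be the measure associated with $\G'$ by Proposition \ref{prop:PD}. Any limit point of the empirical measures of the first $N$ ranked pairs is a coupling as required.
\end{proof}

Put $\bar z(u)=\E_\zeta z^\la$. Under $z^\la\Gamma/\Gamma(z^\la)$, the type has density $\bar z(u)/\int\bar z$. Given the type, only the variables $\zeta_j$ at the ports are reweighted. Hence the surveys of $\Gamma'$ at the old sites are still $S_i(u)$. Its survey at site $0$ is the conditional law of $M'_0$ given the marks at the old sites, and these marks determine the surveys at the ports.

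\section{Contraction of the surveys}\label{sec:contr}

\subsection{Moment estimates}

Suppose that the ports of a star carry i.i.d.\ vectors $(F_j,p_j,G_j,x_j)$ with $0\le F_j\le1-p_j\le G_j\le1$ and $x_j\ge0$. We call their law \emph{admissible} if
\[
\|F-\tfrac12\|_2\le2\gamma,\qquad\|G-\tfrac12\|_2\le2\gamma,\qquad \E p^{-1}\le2^{7k}.
\]
For a clause $b$, let $F_b\le P_b\le G_b$ be the products of $F_j$, $1-p_j$ and $G_j$ over its ports. Put
\[
A^\pm=\prod\nolimits_\pm(1-F_b),\qquad Q^\pm=\prod\nolimits_\pm(1-P_b),\qquad h_b=\frac1{1-P_b}\sum_{j\in b}x_j\prod_{j'\in b\setminus j}G_{j'} .
\]
When these quantities are computed from the surveys of a type $u$, inequality \eqref{eq:z} gives
\begin{equation}\label{eq:zbar}
Q^+\le\bar z(u)\le A^++A^- .
\end{equation}

\begin{lemma}\label{lem:mom}
Assume that the law is admissible, and let $W$ be a product of at most ten factors from $2^kA^\pm$ and $(2^kQ^\pm)^{-1}$. Let $\xi_b$ be a function of the data at the ports of $b$, with $|\xi_b|\le h_b$. Then $\E W^2\le C$ and
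\[
\E\Big[W\Big(\sum_bh_b\Big)^2\Big]\le Ck^4\|x\|_2^2,\qquad
\E\Big[W\Big(\sum\nolimits_+\xi_b-\sum\nolimits_-\xi_b\Big)^2\Big]\le Ck^32^{-k}\|x\|_2^2 .
\]
Moreover, $2^kA^\pm$ and $2^k\prod_\pm(1-G_b)$ tend to $1$ in probability as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $s\le20$, and consider a clause with $k'\in\{k-2,k-1\}$ ports. If some port has $G_j\le3/4$, then $P_b\le3/4$. Otherwise we use $1-P_b\ge\max_jp_j\ge\prod_jp_j^{1/k'}$. Since $\P(G>3/4)\le64\gamma^2$, H\"older's inequality gives
\begin{equation}\label{eq:bad}
\E\big[(1-P_b)^{-s};\ \text{all }G_j>3/4\big]\le2^{7ks}(64\gamma^2)^{k'-s}\le2^{-k^2/3}.
\end{equation}
Also, $\E F_b$ and $\E G_b$ are $2^{-k'}(1+O(k\gamma))$, and $\E G_b^2\le C4^{-k}$. As $k\alpha2^{-k}=k\log2+o_k(1)$, we obtain
\[
\E(Q^\pm)^{-s}=\exp\Big\{\frac{k\alpha}2\,\E\big[(1-P_b)^{-s}-1\big]\Big\}\le C2^{sk},
\]
and likewise $\E(A^\pm)^s\le C2^{-sk}$. Thus $\E W^2\le C$. The same estimates show that $\sum_\pm F_b$ and $\sum_\pm G_b$ are $k\log 2+o_k(1)$ in probability, and that $\sum G_b^2=o_k(1)$. This proves the last assertion.

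Inserting a clause $b$ multiplies $W$ by at most $(1-P_b)^{-10}$. In the $j$-th term of $h_b$, bound $P_b$ by the product over the other $k-2$ ports, which is independent of $x_j$. By \eqref{eq:bad},
\[
\E\big[h_b(1-P_b)^{-10}\big]\le Ck2^{-k}\|x\|_2,\qquad \E\big[h_b^2(1-P_b)^{-10}\big]\le Ck^24^{-k}\|x\|_2^2 .
\]
The Mecke formula for the Poisson process of clauses, whose total rate is $k\alpha\le k2^k$, now gives the first inequality.

For the second, condition on everything except the signs of the clauses. By the Cauchy--Schwarz and Khintchine inequalities, the conditional expectation is at most $C\widetilde W\sum_bh_b^2$, where $\widetilde W^2$ is the conditional mean of $W^2$. Inserting a clause multiplies $\widetilde W$ by at most $(1-P_b)^{-10}$. The Mecke formula then gives the bound $Ck\alpha\cdot k^24^{-k}\|x\|_2^2$.
\end{proof}

\subsection{Tail estimates}

\begin{lemma}\label{lem:tail}
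For almost every $(\omega,u)$, we have $\E_v\,p^{-1}\le2^{6k}$.
\end{lemma}

\begin{proof}
Let $K_\eta(u)=\E_v(p\vee\eta)^{-1}$. The bound $K_\eta\le2^{6k}$ is trivial for $\eta=2^{-6k}$. We assume it almost surely for some $\eta$ and deduce it for $\eta^2$, which suffices.

Replace each factor $1-P_b$ of $Q^\pm$ by $(1-P_b)\vee\eta$, which is at least $\max_j(p_j\vee\eta)$. By Lemma \ref{lem:apriori}, the proof of Lemma \ref{lem:mom} bounds the negative fifth moment of the modified product by $C2^{5k}$. If $t\ge\eta$ and $Q^\pm\le t$, then the modified product is also at most $t$. So for almost every $(\omega,u)$,
\begin{equation}\label{eq:Qtail}
\P(Q^\pm\le t\mid\omega,u)\le C2^{5k}t^5\qquad(t\ge\eta).
\end{equation}
By Proposition \ref{prop:cavity}(c), \eqref{eq:z} and Jensen's inequality, the value $p'$ at site $0$ satisfies
\[
p'\ge\frac{\E_\zeta[z^\la L^-]}{2\bar z(u)}\ge\frac{(Q^-)^2}4 .
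\]

Let $U$ be the set of types with $K_{\eta^2}>2^{6k}$. Suppose that the event $\{\Gamma(U)>0\}$, which depends only on $\omega$, has positive probability. The set $U$ is determined by the surveys at the old sites. The corresponding event for $\Gamma'$ is therefore contained in this one. The two events have the same probability, so they agree almost surely. On this event, $\Gamma'(\cdot\mid U)$ thus has the same law as $\Gamma(\cdot\mid U)$. Under $\Gamma'(\cdot\mid U)$ the type has density $\bar z/\bar z_U$ with respect to the uniform law on $U$, where $\bar z_U$ is the mean of $\bar z$ over $U$.

Let $\eta^2\le t\le1$. If $\bar z_U<\sqrt t$, then $Q^+<2\sqrt t$ for at least half of the types in $U$, by \eqref{eq:zbar}. Otherwise the density is at most $2/\sqrt t$. By \eqref{eq:Qtail}, the expected $\Gamma'(\cdot\mid U)$-probability of $\{p'<t\}$ is at most
\[
C2^{5k}\big(t^{5/2}+t^{-1/2}t^{5/2}\big)\le C2^{5k}t^2 .
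\]
Integrating, the mean of $(p'\vee\eta^2)^{-1}$ is at most $1+C2^{5k}\le2^{6k}$. But by equality of the laws this mean is the mean of $K_{\eta^2}$ over $U$, which exceeds $2^{6k}$. This is a contradiction.
\end{proof}

Given at most three types, take at each site the minimum of their values of $F$ and of $p$, and the maximum of their values of $G$. By Lemmas \ref{lem:apriori} and \ref{lem:tail}, the resulting law is admissible. Bound \eqref{eq:zbar} then holds for all these types at once. We call this \emph{merging} the types.

\begin{lemma}\label{lem:finite}
We have $\E\int S_1(u)(|\tau|)^2du\le C4^{-k}$. In particular, all symbols $\tau_i$ are almost surely finite, and $\nu$ is the product measure under which site $i$ is false with probability $\mm(\tau_i)$.
\end{lemma}

\begin{proof}
Fix $K$ and let $x_j=S_j(u)(|\tau|\wedge K)$. By Proposition \ref{prop:cavity}(b), $|\tau_0'|$ vanishes if there is a warning. Otherwise $|\tau_0'|\wedge K$ is at most $1$ plus the sum of $|\tau_j|\wedge K$ over the ports of the active clauses. The probability that no clause other than $b$ is a warning is at most $A^+A^-/(1-F_b)$. Since $z^\la\le2$, the value of $x$ at site $0$ satisfies
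\begin{equation}\label{eq:size}
x'\le\frac{2A^+A^-}{Q^+}\Big(1+\sum_bh_b\Big).
\end{equation}
By Jensen's inequality, the density of the new type is at most $\bar z(u)\int\bar z(u'')^{-1}du''$. Merge $u$ and $u''$, and apply \eqref{eq:zbar} and Lemma \ref{lem:mom}. Averaging over $\omega$ and $u$, and using that $\Gamma'$ has the law of $\Gamma$, we get
\[
\E x^2\le C4^{-k}(1+k^4\,\E x^2).
\]
Since $x\le K$, it follows that $\E x^2\le C4^{-k}$. Now let $K\to\infty$. The description of $\nu$ holds because distinct residual components are independent.
\end{proof}

From now on, a survey means only the law of $\tau$.

\subsection{The survey recursion}

Given a star and surveys $S_j$ at its ports, draw independent $\tau_j\sim S_j$. Put
\[
X^\pm=\prod\nolimits_\pm\Big(1-\prod_{j\in b}\mm(\tau_j)\Big),\qquad z=X^++X^- .
\]
Let $\RR_\la$ be the law of the symbol $\tau'_0$ of Proposition \ref{prop:cavity}(b), after reweighting by $z^\la$. By Lemma \ref{lem:finite}, the survey of $\Gamma'$ at site $0$ is $\RR_\la$ computed from the $S_j(u)$.

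For a tree $\tau$, let $\ent(\tau)$ be the logarithm of its number of solutions divided by $|\tau|$. Put $\ent(\tr)=\ent(\fa)=0$, so that $0\le\ent\le\log2$.

\begin{lemma}\label{lem:compare}
Let $\RR$ and $\RR'$ be computed on the same star from $(\la,S_j)$ and $(\la',S_j')$, and let $\Delta=|\la-\la'|$. Suppose that $F_j\le S(\tau=\fa)$, $p_j\le1-S(\mm)$ and $G_j\ge S(\tau\neq\tr)$ for $S=S_j$ and for $S=S_j'$. Put
\[
x_j=\|S_j-S_j'\|+\Delta\big(S_j(|\tau|)+S_j'(|\tau|)\big).
\]
Then there are $\xi_b$, depending only on the ports of $b$, such that $|\xi_b|\le h_b$ and
\begin{align}
\|\RR-\RR'\|&\le C\Big|\sum\nolimits_+\xi_b-\sum\nolimits_-\xi_b\Big|+\frac{CA^+A^-}{Q^+}\Big(\Delta+\sum_bh_b\Big),\label{eq:cmp1}\\
\big|2^{-\la}\RR(\ent)-2^{-\la'}\RR'(\ent)\big|&\le\frac{CA^+A^-}{(Q^+)^2}\Big((A^++A^-)\sum_bh_b+A^+A^-\Delta\Big).\label{eq:cmp2}
\end{align}
\end{lemma}

\begin{proof}
In this proof $\E$ refers to the symbols $\tau_j$. Let
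\[
\beta_b=\E\Big(1-\prod_{j\in b}\mm(\tau_j)\Big)^\la\in[1-P_b,\,1-F_b],
\]
with $0^\la=0$. Changing the survey at port $j$ affects $\beta_b$ only if no other port of $b$ has symbol $\tr$. By \eqref{eq:soft}, changing $\la$ affects the integrand by at most $\Delta\sum_{j\in b}|\tau_j|$, and only if $b$ is active. Hence $|\beta_b-\beta_b'|\le(1-P_b)h_b$. So $\xi_b=\log(\beta_b/\beta_b')$ satisfies $|\xi_b|\le h_b$.

Let $B^\pm=\prod_\pm\beta_b$ and $B=B^++B^-$, and let $\mathcal E$ be the event that there is no warning. The unnormalized version of $\RR$ is
\[
\mathcal N=B^+\delta_\fa+B^-\delta_\tr+\mathcal D,\qquad
\mathcal D=\E\big[z^\la\delta_{\tau_0'}-(X^+)^\la\delta_\fa-(X^-)^\la\delta_\tr;\ \mathcal E\big].
\]
Its mass $\bar z$ lies in $[B/2,B]$ and is at least $Q^+$. Also $\|\mathcal D\|\le4A^+A^-$. Put $\widetilde{\mathcal N}=\E[(z/2)^\la\delta_{\tau_0'};\mathcal E]$. We claim that
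\begin{equation}\label{eq:D}
\|\mathcal D-\mathcal D'\|\le CA^+A^-\Big(\Delta+\sum_bh_b\Big),\qquad
\|\widetilde{\mathcal N}-\widetilde{\mathcal N}'\|\le CA^+A^-\sum_bh_b .
\end{equation}

To see this, first change the surveys one port at a time. A change at $j\in b$ matters only if no other port of $b$ has symbol $\tr$ and no other clause is a warning. This has probability at most $A^+A^-(1-F_b)^{-1}\prod_{j'\in b\setminus j}G_{j'}$. Next change $\la$. Let $V$ be the sum of $|\tau_j|$ over the ports of the active clauses. On $\mathcal E$ we have $X^\pm\ge2^{-V}$ by \eqref{eq:soft}. So the integrands of $\mathcal D$ and $\widetilde{\mathcal N}$ change by at most $C\Delta(1+V)$ and $C\Delta V$ respectively. As $\Delta\,\E[V;\mathcal E]\le A^+A^-\sum_bh_b$, the claim follows.

The measures $\mathcal N/B$ and $\mathcal N'/B'$ have mass in $[1/2,1]$. Hence $\|\RR-\RR'\|\le C\|\mathcal N/B-\mathcal N'/B'\|$. We have
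\[
\Big|\frac{B^+}B-\frac{B'^+}{B'}\Big|\le\Big|\sum\nolimits_+\xi_b-\sum\nolimits_-\xi_b\Big|,\qquad
\Big|\frac1B-\frac1{B'}\Big|\le\frac{\sum_bh_b}{Q^+}.
\]
Together with \eqref{eq:D}, this proves \eqref{eq:cmp1}. For \eqref{eq:cmp2}, write $2^{-\la}\RR(\ent)=\widetilde{\mathcal N}(\ent)/\bar z$. Then use \eqref{eq:D}, the bound $\widetilde{\mathcal N}(\ent)\le A^+A^-$, and
\[
|\bar z-\bar z'|\le(A^++A^-)\sum_bh_b+\|\mathcal D-\mathcal D'\|.\qedhere
\]
\end{proof}

A \emph{regular fixed point} is a pair $(\la,\SSS)$, where $\la\in(0,1]$ and $\SSS$ is a law on surveys, with two properties. First, if the $S_j$ are i.i.d.\ from $\SSS$ and the star is independent of them, then $\RR_\la$ has law $\SSS$. Second, under $\SSS$, both $S(\tau=\fa)$ and $S(\tau\ne\tr)$ are within $\gamma$ of $\frac12$ in $L^2$, and $\E(1-S(\mm))^{-1}\le2^{6k}$.

\begin{prop}\label{prop:1rsb}
Almost surely, the surveys $S_i(u)$ do not depend on $u$. If $\SSS$ denotes their law over $v$, then $(\la,\SSS)$ is almost surely a regular fixed point.
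\end{prop}

\begin{proof}
Let $D=\E\iint\|S_1(u)-S_1(u')\|^2\,du\,du'$. We compute $D$ from site $0$ of $\Gamma'$. The pair of types has density at most $\bar z(u)\bar z(u')\int\bar z(u'')^{-2}du''$. Merge the three types, and note that $\pi\le1-\mm(\tau)$. Apply \eqref{eq:zbar}, \eqref{eq:cmp1} with $\Delta=0$, and Lemma \ref{lem:mom}. This gives
\[
D\le C\big(k^32^{-k}+k^44^{-k}\big)D ,
\]
so $D=0$ for large $k$.

The law $\SSS$ is the limiting empirical law of the surveys at the old sites. It is therefore the same for $\Gamma$ and $\Gamma'$. Given $(\la,\SSS)$, the survey of $\Gamma'$ at site $0$ has law $\SSS$. It also equals $\RR_\la$ of i.i.d.\ samples from $\SSS$. Regularity follows from Lemmas \ref{lem:apriori} and \ref{lem:tail}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Identifying the parameter}

For a regular fixed point, put $s(\SSS)=\int S(\ent)\,d\SSS$.

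\begin{lemma}\label{lem:mono}
Every regular fixed point satisfies
\begin{equation}\label{eq:asym}
\int S(\tau\notin\{\tr,\fa\})\,d\SSS=(1+o_k(1))2^{\la-1-k},\qquad s(\SSS)=(1+o_k(1))2^{\la-1-k}\log2 .
\end{equation}
Let $(\la,\SSS)$ and $(\la',\SSS')$ be regular fixed points for the same $\alpha$. If $\la=\la'$ then $\SSS=\SSS'$, and if $\la<\la'$ then $s(\SSS)<s(\SSS')$.
\end{lemma}

\begin{proof}
Take $p=1-S(\mm)$. Inequality \eqref{eq:size} holds for the recursion $\RR_\la$. As in Lemma \ref{lem:finite}, it gives $\|S(|\tau|)\|_2\le C2^{-k}$.

With probability $\prod_b(1-G_b)$ no clause is active. Then $z=2$, and $x$ is an isolated variable with $\ent=\log2$. On the rest of $\mathcal E$ we have $V\ge1$, so by Lemma \ref{lem:mom} this part contributes $O(k^24^{-k})$ to each integral in \eqref{eq:asym}. By the same lemma, $2^k\bar z\to2$ and $4^k\prod_b(1-G_b)\to1$ in probability. The variable $2^k\prod_b(1-G_b)/\bar z$ is at most $2^kA^+A^-/Q^+$, so it is bounded in $L^2$. This proves \eqref{eq:asym}.

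Let $D$ be the infimum of $\E\|S-S'\|^2$ over couplings of $\SSS$ and $\SSS'$. Use nearly optimal couplings at the ports, and merge the two surveys at each port. Then $\|x\|_2^2\le CD+C4^{-k}\Delta^2$, up to an arbitrarily small error. By \eqref{eq:cmp1} and Lemma \ref{lem:mom},
\[
D\le Ck^32^{-k}\big(D+4^{-k}\Delta^2\big)+C4^{-k}\Delta^2 .
\]
Hence $D\le C4^{-k}\Delta^2$. This proves uniqueness when $\Delta=0$, and gives $\|x\|_2\le C2^{-k}\Delta$. Now \eqref{eq:cmp2} yields
\[
\big|2^{-\la}s(\SSS)-2^{-\la'}s(\SSS')\big|\le Ck^24^{-k}\Delta .
\]
Both terms on the left are of order $2^{-k}$, by \eqref{eq:asym}. So the increase of the factor $2^\la$ dominates, and $s(\SSS)<s(\SSS')$ when $\la<\la'$.
\end{proof}

\begin{prop}\label{prop:unique}
Let $\alpha\in I$ satisfy \eqref{eq:f}. The pair $(\la,\SSS)$ is deterministic, and it is the same for all limits taken along sequences satisfying \eqref{eq:ND}. Moreover, $s(\SSS)\le\ff(\alpha)$, with equality if $\la<1$.
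\end{prop}

\begin{proof}
Let $\mathcal C$ be the cluster of a uniform solution. Then $\log|\mathcal C|$ is the sum over the residual components of the logarithms of their numbers of solutions. For any $K$, the quantity $n^{-1}\log|\mathcal C|$ differs from the average of $\ent(\tau)\one\{|\tau|\le K\}$ over the variables by at most the density of $\{|\tau|>K\}$. By Lemma \ref{lem:finite} and Proposition \ref{prop:1rsb}, it converges to $s(\SSS)$, jointly with $\G_n$.

Since $|\mathcal C|\le Z$, we get $s(\SSS)\le\ff(\alpha)$. If $\la<1$, then $|\mathcal C|/Z$ has a positive limit, and equality holds. Now suppose that two realizations, of the same limit or of different limits, had $\la<\la'$. By Lemma \ref{lem:mono},
\[
\ff(\alpha)=s(\SSS)<s(\SSS')\le\ff(\alpha),
\]
which is impossible. So $\la$ is unique, and then so is $\SSS$.
\end{proof}

We denote this pair by $(\la(\alpha),\SSS_\alpha)$. Given the surveys, the symbols $\tau_i$ are independent across sites and across clusters, and $\nu$ is a product measure. By the law of large numbers, replicas from different clusters have overlap $q_0(\alpha)$ and replicas from the same cluster have overlap $q_1(\alpha)$, where
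\begin{equation}\label{eq:q}
q_0(\alpha)=\int\big(S(1-2\mm)\big)^2\,d\SSS_\alpha,\qquad q_1(\alpha)=\int S\big((1-2\mm)^2\big)\,d\SSS_\alpha .
\end{equation}
The bounds in Theorem \ref{thm2} follow from the overlap gap and the density of frozen sites.

\subsection{Convergence in measure}

\begin{proof}[Proof of Theorem \ref{thm1}\textnormal{(a)} and Theorem \ref{thm2}]
By Propositions \ref{prop:PD} and \ref{prop:unique}, the asserted limits hold along every sequence satisfying \eqref{eq:f} and \eqref{eq:ND}. It remains to find such sequences.

Let $J\subset I$ be a compact interval. With probability $1-O(1/n)$, the formula is satisfiable throughout $J$. On this event at most $n/t$ clauses reduce $\log Z$ by $t$ or more. Writing $\rho_n(\alpha,t)=\P(Z_{m+1}\le e^{-t}Z_m)$, we get
\[
\int_J\rho_n(\alpha,t)\,d\alpha\le1/t+O(1/n).
\]
Let $J_n(K)$ be the set of $\alpha\in J$ such that $\rho_n(\alpha,K4^j)\le2^{-j}$ for all $j\ge1$ with $4^j\le n$. By Markov's inequality, its complement in $J$ has measure at most $1/K+o(1)$. If $\alpha\in J_n(K)$ for infinitely many $n$, then \eqref{eq:ND} holds along these $n$.

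For almost every $\alpha$ this happens for some $K$. So $\la(\alpha)$, $q_0(\alpha)$ and $q_1(\alpha)$ are defined almost everywhere. They are measurable, being limits along these sequences.

Suppose that convergence in measure fails on $J$. Then, for some $\eta>0$ and infinitely many $n$, the distance to the limit exceeds $\eta$ on a set $J_n'$ of measure at least $\eta$. Take $K>2/\eta$. The set of $\alpha$ that belong to $J_n'\cap J_n(K)$ for infinitely many $n$ has positive measure. It therefore contains a point satisfying \eqref{eq:f}, which is a contradiction.
\end{proof}

\subsection{The value of the parameter}

\begin{proof}[Proof of Theorem \ref{thm1}\textnormal{(b)}]
We first show that $c\ge\mathsf c(\la)-o_k(1)$ for every $\la=\la(\alpha)\in(0,1]$. Let $t=2^{\la-1}\le1$. A clause \emph{supports} a variable if that variable provides its only true literal. Let $U(\sigma)$ be the number of unsupported variables of a solution $\sigma$.

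Given that $\sigma$ is a solution, each clause independently supports a uniform variable with probability $k/(2^k-1)$. Poissonizing the number of clauses costs a factor $O(\sqrt n)$. Hence
\[
\E\sum_\sigma t^{U(\sigma)}\le O(\sqrt n)\,2^n(1-2^{-k})^m\Big(1-(1-t)e^{-km/((2^k-1)n)}\Big)^n
\le\exp\Big\{n2^{-k}\big(c-\tfrac12\log2-1+t+o_k(1)\big)\Big\}.
\]
An unsupported variable is not frozen. By \eqref{eq:asym}, the cluster of a uniform solution alone contributes at least $\exp\{n2^{-k}(t\log2+t\log t-o_k(1))\}$ to the sum, w.h.p. Markov's inequality now gives $c\ge\mathsf c(\la)-o_k(1)$.

For the opposite bound we estimate the slope of $\ff$. Let $z$ be the factor associated with one new clause. By the argument above, $\log(Z_m/Z_{m+1})$ converges in law to $-\log\G(z)$, in measure on $I$. By the mapping theorem, as in the proof of Proposition \ref{prop:cavity},
\[
\E[-\log\G(z)]=-\frac1\la\,\E\log\Gamma(z^\la)\ge\frac1\la\,\E\,\Gamma(z=0)\ge\frac{2^{-k}(1-\delta)^k}{\la}.
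\]
Put $y(c)=2^k\ff(2^k\log2-c)$, which is nondecreasing. Sum over $m$, truncate the summands, and use monotone convergence. This gives $y'(c)\ge(1-o_k(1))/\la$ almost everywhere.

Let $g(y)=\log_2(2y/\log2)$. By Proposition \ref{prop:unique} and \eqref{eq:asym}, there is $\eta=o_k(1)$ with $0<\la\le g(y+\eta)$ almost everywhere. Thus $\int_{(\log2)/2}^{y(c)+\eta}g$ is nonnegative and nondecreasing in $c$, and its derivative is at least $1-o_k(1)$. Integrate from $c_\sat=2^k\log2-\alpha_\sat=\mathsf c(0)+o_k(1)$ to $c$. If $\la(\alpha)<1$, then $y(c)=2^{\la-1}\log2+o_k(1)$, and we obtain
\[
c-\mathsf c(0)\le\int_0^\la\theta\,2^{\theta-1}(\log 2)^2\,d\theta+o_k(1)=\mathsf c(\la)-\mathsf c(0)+o_k(1).\qedhere
\]
\end{proof}

\appendix
\section{A priori estimates}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
Let $H$ be the binary entropy in natural units, and recall that $\alpha2^{-k}\ge\log2-2^{1-k}$. Two assignments at distance $xn$ both satisfy a random clause with probability at most $1-2^{1-k}+2^{-k}(1-x)^k$. The expected number of pairs of solutions at this distance is thus at most $e^{n\phi(x)+O(1)}$, where
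\[
\phi(x)=H(x)-\big(1-(1-x)^k\big)\log2+2^{2-k}.
\]
We check that $\phi<0$ on $[\delta,\frac12-k\delta]\cup[\frac12+k\delta,1]$.

For $\delta\le x\le1/(10k)$, use $H(x)\le x(1+\frac k2\log2)$ and $1-(1-x)^k\ge0.95kx$. For $1/(10k)\le x\le3k^{-1}\log k$, the first term is $o_k(1)$, while the second is at most $-0.06$. For larger $x$, use $H(x)-\log2\le-2(x-\frac12)^2$. When $x\le\frac12-\frac1k$ we have $(1-x)^k\le k^{-3}$. When $x\ge\frac12-\frac1k$ we have $(1-x)^k\le e^22^{-k}$ and $(x-\frac12)^2\ge k^22^{-k}$. A union bound over the distances proves the first claim.

Call a set of variables \emph{closed} for a solution $\sigma$ if every clause that supports one of its variables contains another of them. The set on which another solution differs from $\sigma$ is closed, and unions of closed sets are closed. Within a cluster, these difference sets have size less than $\delta n$. So if the cluster of $\sigma$ has at least $\delta n$ variables that are not frozen, then $\sigma$ has a closed set of size $xn$ with $\delta\le x\le2\delta$.

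For a given $\sigma$ and a given set of this size, a random clause satisfied by $\sigma$ and violating closedness occurs with probability $(1+o(1))k2^{-k}x(1-x)^{k-1}$. The expected number of solutions together with such a closed set is therefore at most
\[
\exp\big\{n\big(2^{1-k}+x\log(e/x)-0.9\,kx\log2\big)\big\}.
\]
This is exponentially small, since $\log(1/x)\le\frac k2\log2$.
\end{proof}

\end{document}
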